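\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{define}{Definition}
\newcommand{\one}{\mathbf 1}

\title{Strongly Regular Graphs Have Polylogarithmic\\ Weisfeiler--Leman Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The $t$-vertex condition tries to detect the symmetry of a strongly
regular graph by counting small subgraphs. Iterating such counts on
tuples of at most $n$ vertices leads to the Weisfeiler--Leman
refinement. For general graphs of order $v$, this refinement may need
$n$ linear in $v$ to determine the graph and its orbits. For strongly
regular graphs the known upper bounds were powers of $v$.

We prove that $n=O(\log^{66}v)$ suffices for every strongly regular
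graph: the refinement then determines the graph up to isomorphism, and
its classes of pairs are the orbits of the automorphism group. This gives
a purely combinatorial isomorphism test for strongly regular graphs in
quasipolynomial time. The proof rests on a new isoperimetric inequality
and uses no group theory.
\end{abstract}

\section{Introduction}

How much of the symmetry of a strongly regular graph can be seen by
counting? Hestenes and Higman \cite{HH} proposed to count the subgraphs
of order at most $t$ through a pair of vertices. Klin conjectured that
for some fixed $t$ these numbers single out the rank~3 graphs \cite{FKM}.
Reichard \cite{Rei} showed that $t=7$ is not enough; see \cite{Pech,BIK}
for later work.

Rank~3 graphs are rare, and the question makes sense for all strongly
regular graphs. One would like to find the orbits on pairs, and to
recognise the graph itself, by counting alone. The standard tool is the
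refinement of Weisfeiler and Leman \cite{WL,CFI}, which repeats the
counting on tuples of at most $n$ vertices until nothing changes. It
produces an equivalence relation $\equiv_n$ on tuples
(Section~\ref{sec:wl}). Up to a shift by one, the least $n$ for which it
distinguishes a graph from all others is the \emph{Weisfeiler--Leman
dimension} of that graph. The following is known about graphs of order
$v$.

\begin{enumerate}
\item For general graphs the dimension can be linear in $v$ \cite{CFI}.
The same is true of the value of $n$ needed to find the orbits of a
coherent configuration \cite{EP}.

\item For strongly regular graphs, Babai's argument of 1980 \cite{Bab80}
bounds the dimension by $O(\sqrt v\log v)$. Spielman \cite{Spi} lowered
the exponent of $v$ to $1/3$.

\item Isomorphism of strongly regular graphs was then shown to be
decidable in time $\exp(v^{1/5+o(1)})$ \cite{BCSTW}, and that of all
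graphs in quasipolynomial time \cite{Bab16}. Both algorithms compute with
permutation groups, and these running times do not bound the dimension.

\item Logarithmic or constant bounds are known for special families, such
as the graphs of Latin squares \cite{Mil}, of Steiner designs
\cite{BW,CST}, and of Fon-Der-Flaass \cite{CGGP}. See also \cite{MPY}.
\end{enumerate}

To our knowledge, every previous bound valid for the whole class is a
power of $v$. We obtain a power of $\log v$; logarithms are to base~$2$.

Call a graph \emph{exceptional} if it or its complement is a disjoint
union of complete graphs of equal order, a triangular graph $L(K_u)$, or
a lattice graph $L(K_{u,u})$. Call a tuple $G$ of vertices an
\emph{$n$-base} if $(G,x)\equiv_n(G,y)$ implies $x=y$.

\begin{theorem}\label{thm:base}
Let $\Gamma$ be a non-exceptional strongly regular graph of sufficiently
large order $v$, and let $n\ge(\log v)^{66}$. Then $\Gamma$ has an
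$n$-base of at most $\lceil\log v\rceil^{65}$ vertices.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be any strongly regular graph of sufficiently large order
$v$, and let $n\ge(\log v)^{66}$.
\begin{enumerate}
\item[(a)] Every graph which $\equiv_n$ does not distinguish from
$\Gamma$ is isomorphic to $\Gamma$.
\item[(b)] The $\equiv_n$-classes of pairs of vertices are the orbits of
$\operatorname{Aut}(\Gamma)$ on pairs.
\end{enumerate}
\end{theorem}

\begin{corollary}
Strongly regular graphs have Weisfeiler--Leman dimension $O(\log^{66}v)$.
Refinement alone decides their isomorphism and finds their orbits on
pairs, in time $\exp(O(\log^{67}v))$.
\end{corollary}

The size of the base in Theorem~\ref{thm:base} is best possible up to the
exponent. In the symplectic graph on $2^{2d}-1$ vertices, any set of fewer
than $2d$ vertices is fixed pointwise by a transvection.

We do not settle Klin's conjecture, which allows only one round of
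counting and subgraphs of bounded order. Section~\ref{sec:discussion}
comments on this and on the origins of our methods.

\section{Strongly regular graphs}

Let $\Gamma$ be a strongly regular graph with vertex set $V$ and
parameters $(v,k,\lambda,\mu)$, and let $\Gamma(x)$ denote the set of
neighbours of $x$. We refer to \cite{BvM} for the basic theory. Suppose
that $\Gamma$ is \emph{primitive}, i.e., that it and its complement are
connected. All non-exceptional strongly regular graphs are primitive. The
adjacency matrix $A$ then has eigenvalues $k>r>-m$, where $r>0$ and
$m>1$, and
\begin{equation}\label{eq:srg}
\begin{gathered}
(A-rI)(A+mI)=\mu J,\qquad (k-r)(k+m)=\mu v,\\
k=\mu+rm,\qquad \lambda=\mu+r-m.
\end{gathered}
\end{equation}
In particular, both $\lambda+1$ and $m$ are at most $\mu+r$. We put
\[
p=k/v,\qquad q=v/k.
\]
If $k<v/2$, then the identity $k(k-\lambda-1)=\mu(v-k-1)$ gives
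\begin{equation}\label{eq:mu}
\mu\le 3pk.
\end{equation}
The usual eigenvalue estimate shows that the average valency $\bar k(S)$
of the subgraph induced on a non-empty set $S$ satisfies
\begin{equation}\label{eq:mix}
p|S|-m\le \bar k(S)\le p|S|+r.
\end{equation}

A partition of the vertices of a graph is \emph{equitable} if the number
of neighbours of a vertex in a given part depends only on the part
containing that vertex. It is \emph{discrete} if all parts are singletons.
The \emph{block graph} of a design has the blocks as vertices, adjacent
when they meet. We need two published results. The first is a weak form
of the claw bound; see also \cite{BW2} for this formulation.

\begin{theorem}[Neumaier \cite{Neu}]\label{thm:neu}
If a primitive strongly regular graph is not a conference graph and
$r>m^2(\mu+1)$, then it is the block graph of a Steiner $2$-design or of
a transversal design, with blocks of size $m$.
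\end{theorem}

\begin{theorem}[Babai and Wilmes \cite{BW}; see also \cite{CST}]
\label{thm:bw}
A Steiner $2$-design with $v>1$ blocks of size at least $3$ has a set of
$O(\log v)$ points such that every equitable partition of the incidence
graph in which these points are singletons is discrete.
\end{theorem}

The same statement holds for transversal designs, by the argument of
Miller \cite{Mil}. Start with three points on a block. The three groups
containing them are unions of parts, and they define a Latin square. The
points of these groups which are singletons form a subsquare. Adding a
point outside this subsquare at least doubles its order. Once it is the
whole square, all blocks and all points are singletons.

\section{The Weisfeiler--Leman refinement}\label{sec:wl}

We write the concatenation of tuples as juxtaposition.

\begin{define}
The relation $\equiv_n$, or $\equiv$ for short, is the coarsest
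equivalence relation on tuples of at most $n$ vertices such that
$X\equiv X'$ implies the following.
\begin{itemize}
\item[(W1)] $X$ and $X'$ have the same length, and the same equalities
and adjacencies hold among their entries.
\item[(W2)] The tuples remain equivalent if entries are permuted, deleted
or repeated in the same way in both.
\item[(W3)] If their length is less than $n$, there is a bijection
$z\mapsto z'$ of the vertices such that $Xz\equiv X'z'$ for all $z$.
\end{itemize}
\end{define}

This relation can be computed in time $v^{O(n)}$ by splitting classes
until the conditions hold. The definition also applies to the tuples of
two graphs taken together, each tuple lying within one graph. The graphs
are \emph{distinguished} if their empty tuples are inequivalent.

By (W3), equivalent tuples have the same number of extensions in each
class. For example, equivalent pairs lie in equally many subgraphs of each
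type of order at most $n$.

\begin{define}
The \emph{cell of $Y$ over $X$} is
$[Y|X]=\{Y' : XY'\equiv XY\}$. We put
$h(Y|X)=\log\bigl|[Y|X]\bigr|$.
\end{define}

By (W2), the number $h(Y|X)$ depends only on the underlying sets, so we
may use sets in place of tuples. As long as at most $n$ vertices are
involved, the cells of vertices over $X$ form an equitable partition, and
\[
h(YZ|X)=h(Y|X)+h(Z|XY),\qquad 0\le h(Y|XZ)\le h(Y|X).
\]
We shall often use the two consequences
\begin{gather}
h(y|X)-h(y|Xx)=h(x|X)-h(x|Xy),\label{eq:sym}\\
h(z|X)\le h(y|X)+h(z|Xy).\label{eq:tri}
\end{gather}

\section{An isoperimetric inequality}

A vertex has on average $ps$ neighbours in a set $C$ of size $s$. A vertex
reached along an edge from $C$ may have many more. We show that it
usually has at most a constant times $\sqrt s+ps$. In particular, the
neighbourhood of $C$ has size at least a constant times
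$\min(v,k\sqrt s)$. The blocks of a subdesign of a Steiner design show
that the term $\sqrt s$ is needed.

\begin{proposition}\label{prop:iso}
Let $\Gamma$ be primitive with $k<v/2$. Let $0<\beta\le1$ and suppose that
$\mu+r\le\beta^2k/50$. Let $C$ be a part of an equitable partition, and
$s=|C|$. Then each vertex of $C$ has at most $\beta k$ neighbours $z$ with
\[
|\Gamma(z)\cap C|>100\beta^{-2}(\sqrt s+ps).
\]
\end{proposition}

\begin{proof}
Denote the right-hand side by $d$. If $m>r$, then $\lambda<\mu$. For
$x\in C$ we get
$\sum_{z\in\Gamma(x)}|\Gamma(z)\cap C|\le k+\mu s\le3k(\sqrt s+ps)$, and
the claim follows. So let $m\le r$. Then $m(r+m)\le 2k$.

Let $D_0=\{z:|\Gamma(z)\cap C|>d\}$. This is a union of parts, and
$|D_0|\le ks/d\le\beta^2v/100$. If the claim fails, then every $x\in C$
has more than $\beta k$ neighbours in $D_0$. Let $D$ consist of the
vertices of $D_0$ with at most $\beta k/8$ neighbours in $D_0$. The number
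of walks of length two from $x$ to $D_0$ is at most
\[
k(\lambda+1)+\mu|D_0|\le\beta^2k^2/20.
\]
Hence every $x\in C$ has at least $\beta k/2$ neighbours in $D$.

Let $H=A+mI$, a positive semidefinite matrix, and define non-negative
functions on $V$ by
\[
w=H\one_C,\qquad g=H\one_D,\qquad f=\max(g-\beta k/3,\,0).
\]
On $C$, the function $w$ has a constant value $w_0>0$, and we have
$g\ge\beta k/2$ and $f\ge\beta k/6$. On $D$ we have $w>d$,
$g\le\beta k/8+m\le\beta k/6$, and $f=0$. Products of functions are taken
pointwise. Let $\Pi$ be the orthogonal projection onto the eigenspace of
$-m$. We estimate $\psi=\Pi(wg)$ in two ways.

\emph{Upper bound.} Let $\phi=\one_D-(|D|/v)\one$. Then $H\phi$ differs
from $g$ by a constant, and $\Pi w=0$. With
$\Psi=\operatorname{diag}(\psi)$ it follows that
$\|\psi\|^2=\one_C^TH\Psi H\phi$. The squared Frobenius norm of
$H^{1/2}\Psi H^{1/2}$ is
\[
\sum_{x,z}\psi_x\psi_zH_{xz}^2=\psi^T(m^2I+A)\psi\le m^2\|\psi\|^2.
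\]
Moreover, $\one_C^TH\one_C=sw_0$ and $\phi^TH\phi\le(r+m)|D|$. The
Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:upper}
\|\psi\|^2\le m^2(r+m)\,sw_0\,|D|.
\end{equation}

\emph{Lower bound.} Put $Q=(r+m)\Pi=rI-A+\frac{k-r}{v}J$. For functions
$a,b$ let
\[
\mathcal D(a,b)=\sum_{\text{edges }\{x,z\}}w_xw_z(a_x-a_z)(b_x-b_z).
\]
By \eqref{eq:srg} we have $Aw=rw+\mu s\one$. Expanding, we find
\begin{equation}\label{eq:ground}
(wa)^TQ(wb)=\mathcal D(a,b)-\mu s\sum wab
+\frac{k-r}{v}\Bigl(\sum wa\Bigr)\Bigl(\sum wb\Bigr).
\end{equation}
Since $f$ is a non-decreasing $1$-Lipschitz function of $g$, all terms of
$\mathcal D(f,g)$ are non-negative, and
$\mathcal D(f,f)\le\mathcal D(f,g)$. Also $\frac{k-r}{v}\sum w=\mu s$. So
for $a=b$ the last two terms of \eqref{eq:ground} have a non-positive sum,
by Cauchy--Schwarz. Thus
\[
(wf)^TQ(wf)\le\mathcal D(f,g).
\]

A vertex $x$ with $f_x>0$ lies outside $D$. It therefore has
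$g_x>\beta k/3$ neighbours $z$ in $D$, and each of them satisfies
$g_z\le g_x/2$. Keeping only these edges, we obtain
\begin{equation}\label{eq:lower}
\mathcal D(f,g)\ge\frac{\beta kd}{6}\sum wfg
\ge\frac{\beta^3k^3d}{72}\,sw_0.
\end{equation}
By \eqref{eq:mu} we have $\beta kd/6\ge2\mu s$. So \eqref{eq:ground} and
the first inequality in \eqref{eq:lower} give
$(wf)^TQ(wg)\ge\mathcal D(f,g)/2$. The Cauchy--Schwarz inequality for $Q$
now yields
\[
\mathcal D(f,g)\le4(wg)^TQ(wg)=4(r+m)\|\psi\|^2.
\]

We combine this with \eqref{eq:upper}, \eqref{eq:lower} and
$|D|\le ks/d$. The result is $d^2\le1152\,\beta^{-3}s$, contrary to the
definition of $d$.
\end{proof}

\section{Proof of Theorem 1}

\subsection{Goals and strategy}

Let $\Gamma$ and $n$ be as in Theorem~\ref{thm:base}. A graph and its
complement have the same relation $\equiv$, so we assume $k<v/2$. Put
\[
L=\lceil\log v\rceil,\qquad R=L^{20}.
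\]
Throughout, $v$ exceeds a suitable absolute constant, and all implied
constants are absolute. Every tuple which we use has fewer than
$2L^{65}\le n$ entries. We proceed as follows.
\begin{enumerate}
\item We discard dense graphs and the block graphs of
Theorem~\ref{thm:neu} (Subsection~\ref{sub:easy}).
\item We fix vertices until no small set of further vertices halves the
cells of many vertices (Subsection~\ref{sub:sat}). If we do not have a
base at that point, then many vertices lie in cells of medium size, or
many lie in large cells.
\item In either case we find a quantity which can be multiplied again and
again by fixing a few more vertices, until it exceeds its trivial upper
bound (Subsections~\ref{sub:medium} and~\ref{sub:large}).
\end{enumerate}

\subsection{Easily discarded cases}\label{sub:easy}

\begin{lemma}[cf.\ \cite{Bab80}]
Theorem~\ref{thm:base} holds if $q\le L^{50}$.
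\end{lemma}

\begin{proof}
The metric $|\Gamma(x)\mathbin{\triangle}\Gamma(y)|$ is constant on edges
and constant on non-edges. Its two values differ by a factor of at most
$2$, since $\Gamma$ and its complement have diameter $2$. Its mean on
$V^2$ is $2k(1-p)\ge k$, so both values are at least $k/2$. Hence, with
positive probability, $4\lceil q\rceil L$ random vertices distinguish all
pairs by adjacency.
\end{proof}

This covers the conference graphs.

\begin{lemma}
Theorem~\ref{thm:base} holds if $r>m^2(\mu+1)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:neu} we may assume that $\Gamma$ is a block graph.
As it is not exceptional, $m\ge3$ and $\mu\ge m(m-1)\ge6$. Every point is
on $k/m+1>r>7m^2$ blocks. Three blocks without a common point have at most
$3m^2$ common neighbours. So three distinct blocks are concurrent if and
only if they have more than $3m^2$ common neighbours, and $\equiv$
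preserves concurrency.

Take the $O(\log v)$ points provided by Theorem~\ref{thm:bw} or by the
remark after it. Let $G$ contain two blocks through each of them.
Represent a point by any pair of distinct blocks through it. Call two
points equivalent if they have representatives in the same cell over $G$.
By (W3), every representative of the first point then shares a cell with
some representative of the second. So this is an equivalence relation,
and the chosen points are singletons.

By (W3) again, these classes of points and the cells of blocks over $G$
form an equitable partition of the incidence graph. This partition is
discrete, so $G$ is a base.
\end{proof}

From now on, $q>L^{50}$ and $r\le2m^2\mu$. By \eqref{eq:srg} and
\eqref{eq:mu} we have $q/3\le k/\mu\le3m^3$, and hence
$r\le k/m\le3q^{-1/3}k$. Therefore
\begin{equation}\label{eq:small}
\max(\lambda+1,\,m)\le\mu+r\le q^{-1/4}k\le L^{-12}k.
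\end{equation}
In particular, Proposition~\ref{prop:iso} applies whenever
$L^{-5}\le\beta\le1$.

\subsection{A saturated set of vertices}\label{sub:sat}

Start with $G=\emptyset$. If there is a set $X$ of at most $L^{44}$
vertices such that $h(z|GX)\le h(z|G)-1$ for more than $v/R$ vertices $z$,
add $X$ to $G$. Each step lowers $\sum_zh(z|G)$ by at least $v/R$, and this
sum is initially at most $vL$. So the process ends with $|G|\le L^{65}$.

We shall show that $G$ is a base. \emph{Suppose that it is not.}

From here on all cells are taken over $G$, which we omit from the
notation. Thus $[x|X]$ means $[x|GX]$, and $h(x)$ means $h(x|G)$. We
reserve the word \emph{class} for the cells $[x]$ of vertices over $G$
alone.

\begin{define}
The \emph{minority} of a set $X$ is
\[
M(X)=\{z:h(z|X)\le h(z)-1\}.
\]
A pair $(z,c)$ is \emph{linked over $X$} if $z\in M(Xc)$ and $c\in M(Xz)$.
\end{define}

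The set $M(X)$ is a union of cells over $X$, and it grows with $X$. Hence
a linked pair remains linked over any larger set. The part of a class
outside $M(X)$ is either empty or a single cell over $X$, since such a cell
contains more than half of the class. By the choice of $G$,
\begin{equation}\label{eq:sat}
|M(X)|\le v/R\qquad\text{whenever }|X|\le L^{44}.
\end{equation}
We exploit \eqref{eq:sat} through the following observation.

\begin{lemma}\label{lem:sample}
Let $\Omega\subseteq V\times V$, and suppose that each row
$\{c:(z,c)\in\Omega\}$ has at most $v/R$ elements. Then some set $U$ of at
most $R$ vertices meets at least $R|\Omega|/(2v)$ rows.
\end{lemma}

\begin{proof}
A row of size $\theta v$ is met by $R$ random vertices with probability
$1-(1-\theta)^R$. This is at least $R\theta/2$, since $R\theta\le1$.
\end{proof}

Call a vertex $x$ \emph{ordinary} if at most $10^{-5}k^2$ pairs in
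$\Gamma(x)^2$ are linked over $\emptyset$. This property depends only on
the class of $x$. By \eqref{eq:sym}, a pair $(z,c)$ is linked over
$\emptyset$ as soon as $c\in M(z)$.

\begin{lemma}\label{lem:ordinary}
All but $o(v)$ vertices are ordinary and lie in classes of size greater
than $q^{1/8}$.
\end{lemma}

\begin{proof}
Let $S$ be the union of the classes of size at least $2$. It is non-empty
by assumption. A neighbour of $x\in S$ outside $S$ is adjacent to all of
$[x]$, so $x$ has at most $\max(\lambda,\mu)=o(k)$ such neighbours. By
\eqref{eq:mix}, $|S|=v-o(v)$.

The number of walks $z,x,c$ whose ends are linked over $\emptyset$ is at
most
\[
vk(\lambda+1)+\mu v^2/R=o(vk^2).
\]
So all but $o(v)$ vertices are ordinary.

Finally, let $2\le|[x]|\le q^{1/8}$. By \eqref{eq:small}, all but $o(k)$
neighbours $z$ of $x$ have no other neighbour in $[x]$, and so
$h(x|z)=0$. For two such neighbours $z,c$, \eqref{eq:tri} and
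\eqref{eq:sym} give $h(c|z)\le h(c|x)=h(c)-h(x)\le h(c)-1$. Thus $x$ is
not ordinary.
\end{proof}

Call a class \emph{medium} if its size lies strictly between $q^{1/8}$ and
$q^2$, and \emph{large} if its size is at least $q^2$. We show that each
kind contains fewer than $v/3$ ordinary vertices.

\subsection{Medium classes}\label{sub:medium}

\begin{proposition}\label{prop:medium}
Fewer than $v/3$ ordinary vertices lie in medium classes.
\end{proposition}

\begin{proof}
Otherwise these vertices induce a subgraph of average valency at least
$k/4$, by \eqref{eq:mix}. Call an ordered edge $(x,y)$ of this subgraph
\emph{good} if
\[
h(x|y)\le\tfrac12h(x)+21
\qquad\text{and}\qquad
|\Gamma(x)\cap M(y)|\le k/100.
\]
Fix $x$, and put $s=|[x]|$, so that $ps\le\sqrt s$. By
Proposition~\ref{prop:iso} with $\beta=1/100$, the first condition fails
for at most $k/100$ neighbours $y$. Since $x$ is ordinary, the second
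fails for at most $k/1000$. So the edges which are good in both directions
form a graph of average valency at least $k/5$. Let $\Delta$ be a
non-empty subgraph of it with minimal valency at least $k/10$.

Let $y,z\in\Delta(x)$ with $z\notin M(y)$. Then
\begin{align}
h(x|yz)&=h(x|y)+h(z|xy)-h(z|y)\notag\\
&\le h(x|y)+h(z|x)-h(z)+1\notag\\
&=h(x|y)+h(x|z)-h(x)+1\le43.\label{eq:two}
\end{align}
Also, for $c\in\Delta(x)$ we have by \eqref{eq:sym}
\begin{equation}\label{eq:deep}
h(c|x)\le h(c)-\tfrac1{16}\log q+21.
\end{equation}

Let $Z_i(X)$ be the set of vertices $x$ of $\Delta$ which have a neighbour
$y\in\Delta(x)$ with $h(y|X)\le43i$. If $X$ consists of one vertex of
$\Delta$, then $|Z_0(X)|\ge k/10$. Put $j=\lfloor(\log q)/1000\rfloor$. We
claim that for $i<j$ and $|X|\le1+iR$ there is a set $U$ with $|U|\le R$
and
\begin{equation}\label{eq:grow}
|Z_{i+1}(XU)|\ge\frac{R}{800}\,|Z_i(X)|.
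\end{equation}

For each $x\in Z_i(X)$ choose $y$ as in the definition, and take all pairs
$(z,c)$ of distinct non-adjacent vertices in $\Delta(x)\setminus M(y)$.
There are at least $0.008k^2$ of them. Let $\Omega$ be the set of all
pairs so obtained. Each arises from at most $\mu\le3k^2/v$ vertices $x$,
so $|\Omega|\ge|Z_i(X)|\,v/400$.

For such a pair, \eqref{eq:tri} and \eqref{eq:two} show that $h(x|Xc)$
and $h(x|Xz)$ are both at most $43(i+1)$. The first bound gives
$z\in Z_{i+1}(Xc)$. The second, together with \eqref{eq:deep}, gives
\[
h(c|Xz)\le43j+h(c)-\tfrac1{16}\log q+21\le h(c)-1.
\]
So the row of $z$ in $\Omega$ lies in $M(Xz)$. Now \eqref{eq:grow} follows
from \eqref{eq:sat} and Lemma~\ref{lem:sample}.

After $j$ steps we have a set of at least $(R/800)^jv/(10q)$ vertices.
This exceeds $v$ when $v$ is large, a contradiction.
\end{proof}

\subsection{Large classes}\label{sub:large}

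Suppose that at least $v/3$ ordinary vertices lie in large classes. Now
two neighbours of a vertex need not come close to determining it. Instead
we shall shrink its cell as far as possible while most pairs of its
neighbours remain unlinked. Any further shrinking then creates linked
pairs, and these in turn shrink the cells of other vertices.

The ordinary large classes induce a subgraph of average valency at least
$k/4$. Repeatedly delete a class whose vertices have fewer than $k/10$
neighbours in what remains. We are left with a non-empty union $V_0$ of
classes such that
\[
\Delta(x):=\Gamma(x)\cap V_0
\]
has at least $k/10$ elements for each $x\in V_0$. By \eqref{eq:mix},
$|V_0|\ge v/11$. All sets whose minority is taken below have at most
$L^{44}$ elements, so \eqref{eq:sat} applies to them.

\subsubsection*{Crowded pairs}

A neighbour $z$ of $x\in V_0$ is \emph{light} if
\[
\frac{|\Gamma(x)\cap[z]|}{|[z]|}=\frac{|\Gamma(z)\cap[x]|}{|[x]|}
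\le L^5p.
\]
Since $[x]$ is large, Proposition~\ref{prop:iso} with $\beta=L^{-2}$ shows
that all but $L^{-2}k$ neighbours of $x$ are light.

A pair $(z,c)$ is \emph{crowded in} a set $W$ if
$|W\cap\Gamma(z)\cap\Gamma(c)|>L^{11}p^2|W|$. For $x\in V_0$, let
$\varepsilon(x|X)$ be the proportion of the pairs in $\Delta(x)^2$ which
are crowded in $[x|X]$.

\begin{lemma}\label{lem:crowd}
Let $x\in V_0$.
\begin{enumerate}
\item[(a)] We have $\varepsilon(x|\emptyset)\le1/100$.
\item[(b)] Let $N$ contain a proportion $\varepsilon_0\le1/50$ of
$\Delta(x)^2$, and suppose that
$\varepsilon(x|X)\ge\varepsilon_0+1/(200L)$. Then a proportion at least
$1/(400L)$ of $\Delta(x)^2$ lies outside $N$ and is linked over $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W=[x|X]$ and $s=|W|$. Suppose that $z,c$ are light neighbours of $x$
and that $(z,c)$ is crowded in $W$. The number
$|W\cap\Gamma(z')\cap\Gamma(c')|$ is constant for $(z',c')\in[zc|X]$, and
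its mean over $[z]\times[c]$ is at most $L^{10}p^2s$. Hence
\[
h(zc|X)\le h(z)+h(c)-2.
\]
If neither $z$ nor $c$ lies in $M(X)$, it follows that the pair is linked
over $X$. If both lie in $M(X)$, it is linked trivially. Call the pair
\emph{mixed} in the remaining case.

For $X=\emptyset$ there are no mixed pairs. As $x$ is ordinary,
$\varepsilon(x|\emptyset)\le10^{-3}+O(L^{-2})$. This proves (a).

If $x$ has at most $2L^{-2}k$ neighbours in $M(X)$, then the pairs which
are mixed or have an entry that is not light form a proportion
$O(L^{-2})$, and (b) follows.

Otherwise every vertex of $W$ has more than $2L^{-2}k$ neighbours in
$M(X)$. By Proposition~\ref{prop:iso}, at least $L^{-2}k$ of these have at
most $100L^4(\sqrt s+ps)$ neighbours in $W$. Counting edges, we get
\[
L^{-2}ks\le100L^4(\sqrt s+ps)\,v/R,
\]
and so $p\sqrt s\le L^{-13}$. Thus $L^{11}p^2s<1$, and \emph{every} pair in
$\Delta(x)^2$ is crowded in $W$. At most half of the pairs are mixed. So a
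proportion at least $1/2-1/50-O(L^{-2})$ is linked and lies outside $N$.
\end{proof}

\subsubsection*{Optimal frames}

Let $C\subseteq V_0$ be a class and $Y$ a set of vertices. A \emph{frame
for $C$ over $Y$} is a triple $(S,x,B)$, where $S\subseteq Y$,
$x\in C\setminus M(S)$, and $B$ is a tuple of at most $9L$ vertices. Its
\emph{cost} is
\[
h(x|SB)+100L\,\varepsilon(x|SB)+|B|/4.
\]
Let $\Phi(C,Y)$ be the least cost of such a frame. It does not increase
when $Y$ grows. The choice $S=B=\emptyset$ shows that
$0\le\Phi(C,Y)\le2L$, by Lemma~\ref{lem:crowd}(a). So an optimal frame
satisfies
\begin{equation}\label{eq:opt}
|B|\le8L,\qquad \varepsilon(x|SB)\le1/50,\qquad
\bigl|[x|SB]\bigr|\ge L^{-11}q^2.
\end{equation}
The last inequality holds because some pair of neighbours of $x$ is not
crowded.

For $Y\supseteq Y_0$, say that $Y$ \emph{improves} $C$ if
$\Phi(C,Y)\le\Phi(C,Y_0)-1/4$, and call $Y$ \emph{admissible} if
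$|Y\setminus Y_0|\le L^{22}$. We choose $Y_0$ so that
\begin{equation}\label{eq:improve}
\text{the classes improved by an admissible $Y$ have total size at most }
v/R.
\end{equation}
To do so, start with $Y_0=\emptyset$ and replace it by any $Y$ violating
\eqref{eq:improve}. Each replacement lowers $\sum_C|C|\Phi(C,Y_0)$ by at
least $v/(4R)$. So we stop after at most $8LR$ steps, with
$|Y_0|\le8L^{43}$.

For each class $C\subseteq V_0$ fix an optimal frame $(S_C,x_C,B_C)$ over
$Y_0$, and put $C^*=[x_C|S_C]=C\setminus M(S_C)$. Consider the following
random experiment. Choose $z\in V$ uniformly. If $z$ lies in no $C^*$,
stop. If $z\in C^*$, choose $B$ uniformly subject to
$zB\in[x_CB_C|S_C]$, and put
\[
W=[z|S_CB].
\]
Events which mention $W$ are understood to fail if we stopped.

By (W3), the triple $(S_C,z,B)$ is again an optimal frame, and given $C$,
the tuple $zB$ is uniform in its cell. Hence $W$ is determined by $(C,B)$,
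and \emph{given $(C,B)$, the vertex $z$ is uniform in $W$}.

Write $\Pr_x$ for probability conditioned on $z\in\Gamma(x)$. Then
\begin{equation}\label{eq:ratio}
{\Pr}_x[C,B]=\rho(x,W)\Pr[C,B],\qquad
\text{where }\rho(x,W)=\frac{|\Gamma(x)\cap W|}{p|W|}.
\end{equation}
By \eqref{eq:opt} and Proposition~\ref{prop:iso} with $\beta=L^{-5}$, each
$z\in W$ has at most $L^{-5}k$ neighbours $x$ with $\rho(x,W)>L^{16}$. So
the mean of $\Pr_x[\rho(x,W)>L^{16}]$ over $x\in V$ is at most $L^{-5}$.
Therefore the set
\[
E_0=M(Y_0)\cup\{x:{\Pr}_x[\rho(x,W)>L^{16}]>L^{-2}\}
\]
has at most $2L^{-3}v$ elements.

Enlarge $E_0$ by repeatedly adding a vertex with more than $L^{-2}k$
neighbours in the current set. The size cannot double, since the average
valency would then exceed $L^{-2}k$, contrary to \eqref{eq:mix}. We obtain
a set $E\supseteq E_0$ with $|E|\le4L^{-3}v$, such that every vertex
outside $E$ has at most $L^{-2}k$ neighbours in $E$.

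\subsubsection*{Signals}

\begin{define}
Let $Y$ be admissible. A pair $(z,u)$ is a \emph{signal over $Y$} if
\begin{itemize}
\item[(S1)] it is linked over $Y$;
\item[(S2)] $z\in V_0\setminus E$, and $Y$ does not improve $[z]$;
\item[(S3)] given $z$, the experiment yields $|W\cap M(Yu)|\le|W|/2$ with
probability at least $1/2$.
\end{itemize}
Let $\sigma(Y)$ be the number of signals over $Y$.
\end{define}

The last two conditions hold almost automatically in any neighbourhood
which we shall use.

\begin{lemma}\label{lem:auto}
Let $Y$ be admissible, $x\in V_0\setminus E$ and $u\in V$. Then (S2) and
(S3) hold for all but at most $7L^{-2}k$ vertices $z\in\Delta(x)$.
\end{lemma}

\begin{proof}
At most $L^{-2}k$ neighbours of $x$ lie in $E$, and at most $L^{-2}k$ are
not light. By \eqref{eq:improve}, at most $L^5pv/R\le L^{-2}k$ light
neighbours lie in improved classes. So (S2) fails for at most $3L^{-2}k$
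vertices.

Let $F$ be the event $|W\cap M(Yu)|>|W|/2$. Since $z$ is uniform in $W$
given $(C,B)$, we have $\Pr[F]\le2\Pr[z\in M(Yu)]\le2/R$. As
$x\notin E_0$, it follows from \eqref{eq:ratio} that
\[
{\Pr}_x[F]\le L^{-2}+2L^{16}/R\le2L^{-2}.
\]
So (S3) fails for at most $4L^{-2}k$ further vertices.
\end{proof}

A vertex $x\in V_0\setminus E$ is linked over $\emptyset$ with each of its
light neighbours, because $L^5p\le1/2$. Lemma~\ref{lem:auto} with $u=x$
therefore shows that $\sigma(Y_0)\ge1$.

\begin{lemma}\label{lem:double}
Let $Y\supseteq Y_0$ with $|Y\setminus Y_0|\le L^{22}-2R$. Then there is
a set $Y'\supseteq Y$ with $|Y'\setminus Y|\le2R$ and
$\sigma(Y')\ge2\sigma(Y)$.
\end{lemma}

\begin{proof}
Run the experiment, and choose $u\in V$ uniformly and independently. With
probability at least $\sigma(Y)/(2v^2)$, the pair $(z,u)$ is a signal and
$|W\cap M(Yu)|\le|W|/2$. So we can fix an outcome $(C,B)$, and with it
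$W$, such that
\[
\Omega=\{(x,u)\in W\times V:(x,u)\text{ is a signal over }Y,\
|W\cap M(Yu)|\le|W|/2\}
\]
has at least $\sigma(Y)|W|/(2v)$ elements. The row of $x$ lies in $M(Yx)$.
By Lemma~\ref{lem:sample} there is a set $U$ with $|U|\le R$ which meets
the rows of all $x$ in a set $Z\subseteq W$, where
\[
|Z|\ge\frac{R\,\sigma(Y)\,|W|}{4v^2}.
\]
Put $Y'=Y\cup B\cup U$. This set is admissible.

Let $x\in Z$, and take $u\in U$ with $(x,u)\in\Omega$. Then
$x\notin M(Y_0)$ and $x\in M(Yu)$. Add the elements of $Y\setminus Y_0$ to
$Y_0$ one at a time, and finally add $u$. At some step $x$ enters the
minority. Thus there are a set $S$ with $Y_0\subseteq S\subseteq Y$ and a
vertex $y\in Y\cup\{u\}$ such that
\[
x\notin M(S),\qquad x\in M(Sy).
\]
So $(S,x,By)$ is a frame for $C$ over $Y$. Its cell $[x|SBy]$ lies in
$W\cap M(Yu)$, and hence $h(x|SBy)\le h(x|S_CB)-1$.

On the other hand, $Y$ does not improve $C$. So the cost of $(S,x,By)$
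exceeds the cost of $(S_C,x,B)$ minus $1/4$. The extra vertex $y$ accounts
for only $1/4$, and we conclude that
\[
\varepsilon(x|SBy)\ge\varepsilon(x|S_CB)+\frac1{200L}.
\]

Apply Lemma~\ref{lem:crowd}(b), taking for $N$ the pairs in $\Delta(x)^2$
which are crowded in $W$. A proportion at least $1/(400L)$ of
$\Delta(x)^2$ is not crowded in $W$ and is linked over $SBy$, hence over
$Y'$. By Lemma~\ref{lem:auto}, conditions (S2) and (S3) over $Y'$ exclude
a proportion at most $70L^{-2}$. Therefore $\Delta(x)^2$ contains at least
$k^2/(10^5L)$ signals over $Y'$ which are not crowded in $W$.

A pair which is not crowded in $W$ arises from at most $L^{11}p^2|W|$
vertices $x\in Z$. It follows that
\[
\sigma(Y')\ge\frac{R\,\sigma(Y)\,|W|}{4v^2}\cdot\frac{k^2}{10^5L}\cdot
\frac1{L^{11}p^2|W|}=\frac{L^8}{4\cdot10^5}\,\sigma(Y)\ge2\sigma(Y).
\qedhere
\]
\end{proof}

Since $2R(2L+1)\le L^{22}$, we may apply Lemma~\ref{lem:double} $2L+1$
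times, starting from $Y_0$. This gives more than $v^2$ signals, which is
impossible. So fewer than $v/3$ ordinary vertices lie in large classes.

Together with Proposition~\ref{prop:medium}, this contradicts
Lemma~\ref{lem:ordinary}. Hence $G$ is a base, and Theorem~\ref{thm:base}
is proved.

\section{Proof of Theorem 2}

Suppose first that $\Gamma$ is exceptional. Then its automorphism group is
transitive on vertices, on ordered edges and on ordered non-edges, which
gives (b). A graph not distinguished from $\Gamma$ is strongly regular
with the same parameters. Exceptional graphs of order greater than $28$
are determined by their parameters, by the theorems of Chang, Hoffman and
Shrikhande (see \cite{BvM}). This gives (a).

Otherwise let $G$ be the base provided by Theorem~\ref{thm:base}. Let $X$
be a tuple of length $0$ or $2$ in $\Gamma$, and let $X'$ be an equivalent
tuple in a graph $\Gamma'$. For both (a) and (b) it suffices to find an
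isomorphism $\Gamma\to\Gamma'$ which maps $X$ to $X'$.

By (W3) there is a tuple $G'$ with $XG\equiv X'G'$, and then a bijection
$f$ with $Gz\equiv G'f(z)$ for all $z$. Since $G$ is a base,
$Gz\equiv G'z'$ holds only for $z'=f(z)$. By (W2), $f$ therefore maps $X$
to $X'$.

Given vertices $y$ and $z$, use (W3) to find $z'$ with
$Gyz\equiv G'f(y)z'$. By (W2) we have $z'=f(z)$. By (W1), $y$ and $z$ are
adjacent if and only if $f(y)$ and $f(z)$ are. So $f$ is an isomorphism.
Finally, pairs in the same orbit are always equivalent. This proves
Theorem~\ref{thm:main}.

\section{Discussion}\label{sec:discussion}

\subsection{Origins of the methods}

The reduction by means of Neumaier's theorem is that of Spielman
\cite{Spi}. The first step in the proof of Lemma~\ref{lem:ordinary} is
Babai's spectral argument for the minimal degree \cite{Bab14}. Growth by
repeatedly fixing a few vertices is in the spirit of \cite{Mil,BW,CST}.

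In Proposition~\ref{prop:iso}, the use of the entrywise square of $A+mI$
is familiar from the absolute bound and from work on equiangular lines,
such as \cite{Bal}. Identity \eqref{eq:ground} is the standard ground
state transform. Their combination into an isoperimetric inequality
appears to be new.

Treating logarithms of orbit sizes as entropies is well known \cite{CY}.
The choices of $G$ and $Y_0$ are increment arguments of the kind used for
regularity lemmas. Optimal frames are a finite analogue of the minimal
types of model theory.

\subsection{Open questions}

We have made no attempt to optimise the exponent $66$ or the threshold
for $v$. The resulting algorithm is slower than that of \cite{Bab16}; its
interest is that it does nothing but count.

Our proof uses the relation $\equiv_n$ on long tuples even after the base
has been fixed, namely to spread one optimal frame evenly over its class.
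We do not know whether, after fixing polylogarithmically many vertices,
the coarsest equitable partition is already discrete.

The proof also uses repeated refinement, whereas the $t$-vertex condition
counts subgraphs only once. It would be interesting to know whether every
strongly regular graph is determined by the numbers of its subgraphs of
polylogarithmic order.

\section{Conclusion}

Iterated counting on polylogarithmically many vertices recovers the
isomorphism type and the orbits on pairs of every strongly regular graph.
Thus the behaviour found by Cai, F\"urer and Immerman in general graphs
cannot occur on a polynomial scale in this class. Klin's conjecture, that
a single count of bounded order recognises the rank~3 graphs, remains
open.

\end{document}
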